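\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title{Small Values of Forms of Odd Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{problem}{Problem}
\newtheorem{MainTh}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{keylemma}{Key Lemma}
\newcommand\pf{\noindent\textit{Proof.}\ }
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\vect[2]{#1_1,\,\ldots,\,#1_{#2}}
\begin{document}
\maketitle

\begin{abstract}
A theorem of Schmidt asserts that $r$ real forms of odd degrees at most $d$ take arbitrarily small values simultaneously at nonzero integer points, once the number $N$ of variables is large in terms of $r$ and $d$. We show that $N \geq 2^{(\log_2 6dr)^{c}}$ suffices, where $c = 8^{d^2}$. For cubic forms $N \geq 2^{346}r^{11}$ suffices, in place of Freeman's bound $(10r)^{(10r)^5}$. In both cases the values are bounded by a negative power of the size of the point, uniformly in the forms. The proof depends on repeatedly splitting off a bounded number of coefficient polynomials, and on a quadratic bound for diagonal forms.
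\end{abstract}

\section{Introduction}

We fix an odd integer $d \geq 3$. For a vector $x$ we write $|x|$ for the largest absolute value of an entry, and for a real form $F$ we write $|F|$ for the largest absolute value of a coefficient. W.~M.~Schmidt \cite{S2} proved that if $\vect F r$ are real forms of odd degrees at most $d$ in $N$ variables, and $N$ is large in terms of $d$, $r$ and a given $E>0$, then for all large $P$ there is $x \in \Z^N$ with
\begin{equation}\label{small}
0 < |x| \leq P \qquad\hbox{and}\qquad |F_i(x)| \leq P^{-E}|F_i| \quad (1 \leq i \leq r).
\end{equation}
In particular, the inequalities $|F_i(x)| < \varepsilon$ have a nonzero integer solution for every $\varepsilon > 0$. The number of variables is not determined in \cite{S2}, and this leaves the following.

\begin{problem}\label{prob}
Give an explicit number of variables that suffices in Schmidt's theorem, for all $d$ and $r$.
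\end{problem}

One reason for interest in Problem \ref{prob} is that Schmidt's theorem contains the theorem of Birch \cite{Bi} on rational zeros of rational forms of odd degree. Wooley \cite{Wo} made Birch's theorem explicit, with bounds given by highly iterated exponentials. Lampert, Snowden and Ziegler \cite{LSZ} have since shown that for rational forms of fixed degree a polynomial in $r$ suffices. Real coefficients call for more: one needs zeros of integral forms that are smaller than a small power of the coefficients.\\

For one cubic inequality $|F(x)|<\varepsilon$, an explicit bound was found by Pitman \cite{Pi}, and it was lowered to about $3.6 \cdot 10^8$ by Freeman \cite{F1} and Chow \cite{Ch}. For $r$ cubic inequalities, Freeman \cite{F2} showed that $N > (10r)^{(10r)^5}$ is enough. Spencer and Wooley \cite{SW} remark that no explicit conclusion seems to be available for general forms of higher degree, and we know of none obtained since. Here we solve Problem \ref{prob} in every odd degree. The bound is polynomial in $rE$ when $d = 3$, is quasi-polynomial in $rE$ for each fixed $d \geq 5$, and is triply exponential in $d^2$. (For rational forms of fixed degree it does not improve on \cite{LSZ}, but it controls the size of the zero.)\\

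The method resembles the standard form used by Ananyan and Hochster \cite[\S4]{AH} to bound projective dimension independently of $N$. When polynomials are expanded in a few \emph{front} variables, the number of \emph{coefficients} that occur does not depend on $N$. Once these are dealt with, the front separates from the \emph{tail}, and the construction can be run again. In \cite{AH} the coefficients are adjoined to a subring; we make them vanish at small integer vectors. In the Diophantine setting our construction is a relative of the diagonalization of Brauer \cite{Br} and Birch \cite{Bi}, on which \cite{S2} also rests.

Three things keep the numbers small. First, we use recursion on the number of variables in a monomial, and not on the degree, so that the coefficient polynomials are always sums of diagonal forms. Second, the systems of orderings of Dushnik \cite{Du} and J.~Spencer \cite{Sp} allow $m$ variables to be separated in $O_d(\log\log m)$ passes. Third, we give a quadratic bound in the theorems of Schmidt \cite{S1} and Schlickewei \cite{Sl} on diagonal forms, for whole systems at once.

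\section{The Main Results}

Put $n(b) = 2^{2^b}$. Given an integer $u \geq 2$, we define $b_0, \ldots, b_d$ recursively. Let $b_0$ be the least positive integer with $n(b_0) \geq \max\{2u,\, 2^{13d}\}$, and let
$$b_w = (1 + d^2 2^{d+1})\, b_{w-1} \quad (1 \leq w \leq d), \qquad B(d,u) = n(b_d).$$
We check in \S\ref{size} that $\log_2 B(d,u) \leq (\log_2 2u)^{8^{d^2}}$.

Let $G$ be a finite abelian group. An \emph{odd polynomial over $G$} is a formal sum of monomials of odd degree at most $d$, with coefficients in $G$. We may evaluate it at integer vectors, or substitute integral linear forms for its variables. A system of $M$ such polynomials is the same thing as one odd polynomial over $G^M$.

\begin{MainTh}\label{one}
Let $u \geq 2$ be an integer and let $H$ be sufficiently large in terms of $d$ and $u$. Let $G$ be an abelian group of order at most $H$, and let $F$ be an odd polynomial over $G$ in $N$ variables. Assume that one of the following holds:
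\begin{enumerate}[(1)]
\item $N \geq B(d,u)$.
\item $d = 3$ and $N \geq 2^{311}u^{11}$.
\item $F$ is a diagonal form of degree $d$ and $N \geq 2^{24d}u^2$.
\end{enumerate}
Then there is $x \in \Z^N$ with $0 < |x| \leq H^{1/u}$ and $F(x) = 0$.

In case (1) there are $u$ such vectors $\vect v u$, with disjoint supports, for which every coefficient of $F(t_1v_1 + \cdots + t_uv_u)$ is $0$.
\end{MainTh}

Note that surplus variables may be set equal to $0$. We may therefore always suppose that $N$ is equal to the stated bound.\\

Now let $\vect F r$ be real forms of odd degrees at most $d$ with $|F_i| \leq 1$. Let $E$ be a positive integer, let $u = r(E+2d+2)$, and let $P$ be large. Round the coefficients of $P^{E+d+1}F_i$ to the nearest integers to get an integral form $F_i'$, and put $M = \lfloor P^{E+2d+2} \rfloor$. For $|x| \leq P$ we have
$$|F_i'(x)| < M \qquad\hbox{and}\qquad |P^{E+d+1}F_i(x) - F_i'(x)| \leq N^dP^d \leq P^{d+1}.$$
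Apply Main Theorem \ref{one} to $(F_1', \ldots, F_r')$, with $G = (\Z/M\Z)^r$ and $H = P^u$. At the resulting point every $F_i'(x)$ is divisible by $M$, and so is $0$. Therefore:

\begin{MainTh}\label{two}
Let $r$ and $E$ be positive integers and let $u = r(E+2d+2)$. Let $\vect F r$ be real forms of odd degrees at most $d$ in $N$ variables. Suppose that $N \geq B(d,u)$, or that $d = 3$ and $N \geq 2^{311}u^{11}$, or that the $F_i$ are diagonal of degree $d$ and $N \geq 2^{24d}u^2$. Then \eqref{small} has an integer solution for every $P \geq P_0(d,r,E)$. $\square$
\end{MainTh}

The bounds in the abstract come from $E = 1$. Observe also that if the $F_i$ have integer coefficients of absolute value at most $A$, then they have a common integer zero with $0 < |x| \leq \max\{P_0,\, (2A)^{1/E}\}$.

\section{Preliminary results}

Four lemmas are needed. The first is the box principle.

\begin{lemma}\label{box}
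Let $u$ and $M$ be positive integers and let $|G| \leq H$. Every homomorphism $\Z^{uM} \to G^M$ kills a vector $x$ with $0 < |x| \leq H^{1/u}$.
\end{lemma}

\pf More than $H^M$ integer vectors have all entries in $[0, H^{1/u}]$. Subtract two that have the same image. $\square$\\

The second is the construction in \cite{Sp}. We include the short proof.

\begin{lemma}\label{orders}
Let $b \geq 1$ be an integer. On a set with $n(b)$ elements there is a list of $d2^db$ linear orders with the following property: given an element $j$ and at most $d-1$ other elements, some order in the list places $j$ after all of them.
\end{lemma}

\pf Identify the set with $\mathbb{F}_2^{\ell}$, where $\ell = 2^b$. For $\epsilon \in \mathbb{F}_2^{\ell}$, order the elements $j$ according to the lexicographic order on $j + \epsilon$. Then $j$ comes after $i$ precisely when $\epsilon_p = 1 + j_p$ at the first position $p$ where $i$ and $j$ differ. It therefore suffices to list vectors $\epsilon$ that realize every consistent sequence of $d-1$ conditions of the form $\epsilon_p = c$. There are at most $(2\ell)^{d-1} \leq 2^{2db}$ such sequences. The probability that $d2^db$ independent random vectors all fail to realize a given one is at most $(1 - 2^{1-d})^{d2^db} \leq \exp(-2db)$. Hence some list realizes them all. $\square$\\

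The third collects standard facts about exponential sums. Write $e(\theta) = \exp(2\pi i\theta)$, and let $\|\theta\|$ be the distance from $\theta$ to $\Z$. Fix a smooth even function $\psi \geq 0$, supported in $[-1,1]$, whose Fourier transform satisfies $\widehat\psi \geq 0$ and $\widehat\psi(0) = 1$. The convolution square of a suitable even bump function will do. For odd $k \geq 3$ put $\omega(x) = kx^{k-1}\psi(x^k)$, so that $\omega \geq 0$ and $\omega(0) = 0$. For $T \geq 1$, $\theta \in \R$, and $\beta \in \Q/\Z$ of order $m$, let
$$W(\theta) = \frac1T \sum_{t \in \Z} \omega(t/T)\, e(\theta t^k), \qquad S(\beta) = \frac1m \sum_{t=0}^{m-1} e(\beta t^k).$$
Let $Q(\theta)$ be the smaller of $T$ and $\min_{m \geq 1} \max\{m,\, T^k\|m\theta\|\}$.

\begin{lemma}\label{sums}
The following hold, with implied constants independent of $T$, $\theta$, $\beta$ and $\delta$.
\begin{enumerate}[(a)]
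\item If $\beta$ has order at most $T^{1/4}$ and $|\delta| \leq T^{1/4-k}$, then for each fixed $M$ we have $W(\beta + \delta) = S(\beta)\widehat\psi(T^k\delta) + O(T^{-M})$.
\item For each fixed $\varepsilon > 0$ we have $W(\theta) \ll T^{\varepsilon} Q(\theta)^{-2^{1-k}}$.
\item If $\beta$ has order $m$, then $|S(\beta)| \leq m^{-\kappa}$, where $\kappa = 2^{-19k}$.
\end{enumerate}
\end{lemma}

\pf For (a), let $m$ be the order of $\beta$. Poisson summation on residue classes modulo $m$ gives
$$W(\beta+\delta) = \sum_{h \in \Z} \Bigl(\frac1m\sum_{c=0}^{m-1} e(\beta c^k + hc/m)\Bigr) \int \omega(x)\, e(\delta T^kx^k)\, e(-hTx/m)\, dx.$$
Since $x \mapsto x^k$ is a bijection of $\R$, the term with $h = 0$ is $S(\beta)\widehat\psi(T^k\delta)$. The $j$th derivative of $\omega(x)e(\delta T^kx^k)$ is $O(T^{j/4})$, so $j$ integrations by parts bound each other term by $O(T^{-j/2}|h|^{-j})$.

For (b), Weyl's inequality \cite[Lemma 2.4]{Va} and partial summation give
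$$W(\theta) \ll T^{\varepsilon}(m^{-1} + T^{-1} + mT^{-k})^{2^{1-k}}$$
whenever $|\theta - c/m| \leq m^{-2}$ with $c$ and $m$ coprime. Put $Q = Q(\theta)$. By Dirichlet's theorem there is such a fraction with $m \leq 2T^k/Q$ and $|m\theta - c| \leq Q/(2T^k)$. The definition of $Q$ forces $m \geq Q$, and (b) follows.

For (c) we use the bound $|S(\beta)| \leq 5m^{-1/k}$, which holds for all $m$ and $k$ by \cite{BS}. It settles the case $m \geq 25^k$. If $2 \leq m < 25^k$, the terms with $t = 0$ and $t = 1$ have sum of modulus at most $2\cos(\pi/m) \leq 2 - 4m^{-2}$. Thus $|S(\beta)| \leq 1 - 4m^{-3} \leq m^{-1/m^4} \leq m^{-\kappa}$. $\square$\\

The last lemma is a density increment along $k$th powers, in the manner of S\'ark\"ozy \cite{Sa}. The extremal choice in the proof is like the one that produces spread families in \cite{ALWZ}.

\begin{lemma}\label{spread}
Let $k$ and $s$ be positive integers, let $0 < \eta < 1$, and let $Y$ be large in terms of $\eta$. Let $\vect a s \in G$, where $|G| < Y^{\eta s/2}$. Then there are a nonempty set $J \subseteq \{1, \ldots, s\}$, positive integers $q_j$ for $j \in J$ with $Y_j = Y/q_j^k \geq Y^{1/3}$, and a nonempty set $Z \subseteq \prod_{j \in J}\Omega_j$, where $\Omega_j = \Z \cap [0, Y_j)$, such that:
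\begin{enumerate}[(a)]
\item The sum $\sum_{j \in J} z_jq_j^ka_j$ is the same for all $z \in Z$.
\item Let $U \subseteq J$, and for $j \in J \setminus U$ let $m_j$ be a positive integer with $m_j^k \leq Y^{1/3}$. Then the image of $Z$ in
$\Gamma = \prod_{j \in U}\Omega_j \times \prod_{j \in J \setminus U}\Z/m_j\Z$
has at least $|\Gamma|/\Theta$ elements, where
$$\Theta = (2Y^{\eta/2})^{|U|}\prod_{j \in J \setminus U} m_j^{k\eta}.$$
\end{enumerate}
\end{lemma}

\pf Let $A$ be a largest fiber of the map $y \mapsto \sum y_ja_j$ on $\Z^s \cap [0,Y)^s$. Then $|A| > Y^{s(1-\eta/2)}$. By a \emph{cell} we mean a product $C = C_1 \times \cdots \times C_s$ in which each $C_j$ is either a residue class modulo some $q_j^k \leq Y$, with weight $q_j^{k(1-\eta)}$, or a single integer, with weight $Y^{1-\eta/2}$. Let $\mathrm{wt}(C)$ be the product of the weights. Choose $C$ to maximize $\mathrm{wt}(C)\,|A \cap C|$, and let $J$ index its factors of the first kind. The maximum is at least $|A|$, so $J$ is not empty.

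For $j \in J$, the $j$th coordinate takes at most $2Y_j$ values on $A \cap C$. Replacing $C_j$ by the most frequent value cannot improve the maximum, so $Y^{1-\eta/2}/(2Y_j) \leq q_j^{k(1-\eta)}$. This says that $q_j^k \leq 2^{1/\eta}Y^{1/2}$, which is at most $Y^{2/3}$ for large $Y$.

For $y \in A \cap C$ and $j \in J$ put $z_j = \lfloor y_j/q_j^k \rfloor$, and let $Z$ be the set of vectors so obtained. Then $|Z| = |A \cap C|$, and (a) holds. Prescribing $z_j$ for $j \in U$, and $z_j$ modulo $m_j^k$ for $j \in J \setminus U$, amounts to passing to a smaller cell, because $(q_jm_j)^k \leq Y$. By maximality, the proportion of $Z$ that satisfies such a prescription is at most
$$\prod_{j \in U} \frac{Y^{\eta/2}}{Y_j} \prod_{j \in J \setminus U} m_j^{-k(1-\eta)}.$$
A fiber of $Z \to \Gamma$ is a union of $\prod m_j^{k-1}$ such sets. Since $|\Omega_j| \leq 2Y_j$, it has at most $|Z|\Theta/|\Gamma|$ elements. This proves (b). $\square$

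\section{The basic step: separating front variables from the tail}\label{basic}

We say that a polynomial over $G$ has \emph{width at most $w$} if each monomial with nonzero coefficient involves at most $w$ distinct variables. A polynomial of width at most $1$ is \emph{additive}. An odd polynomial has width at most $d$, and it has width $0$ only if it is zero.

A \emph{contraction} of $F$ is a polynomial $F(t_1v_1 + \cdots + t_pv_p)$, where the $v_i$ are nonzero integer vectors with disjoint supports. Its \emph{size} is $\max |v_i|$. A contraction of a contraction is again a contraction, of size at most the product of the two sizes. Contraction does not increase width.

Let $F$ be odd of width at most $w$, where $w \geq 1$, and suppose that its variables are partitioned into blocks $\vect X m$. A contraction \emph{respects the blocks} if each $v_i$ is supported in one block; the new variable $t_i$ is then assigned to that block. A \emph{pattern} is a set of $w$ distinct blocks, each with a positive exponent. A monomial has this pattern if it is a product of one variable from each of these blocks, raised to the corresponding exponent. The pattern is \emph{absent} if all such monomials have coefficient $0$.

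\emph{An absent pattern remains absent after a contraction that respects the blocks.} Indeed, a monomial of $F$ that contributes to $t_{i_1}^{k_1} \cdots t_{i_w}^{k_w}$ involves a variable from each of $w$ disjoint supports. Since the width is at most $w$, it involves exactly one from each, with exponents $\vect k w$, and so it has the same pattern.

Given a linear order on the blocks, we say that $F$ is in \emph{standard form} if every pattern whose last block has an odd exponent is absent.\\

\noindent{\bf Reaching standard form.}\\

Number the blocks in the given order, and fix an integer $a \geq m$. We shall choose $a$ vectors in each block in turn. When we come to $X_i$, call the variables attached to the vectors already chosen the \emph{front variables}, and call the variables in $X_i$ the \emph{tail variables}. Substitute the chosen vectors into $F$, keep the tail variables, and set the later blocks equal to $0$. The result is a contraction of $F$.

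Let $\mu$ be a monomial of degree at most $d-1$ involving exactly $w-1$ front variables. Its coefficient is a polynomial in the tail variables, and this polynomial is additive, because the width is at most $w$. Let $f_\mu$ be the sum of its terms of odd degree. We call the $f_\mu$ the \emph{coefficient polynomials}. As there are fewer than $a^2$ front variables, there are at most $a^{2d-2}$ coefficient polynomials, however large the blocks may be.

Suppose that at each stage we can find $a$ nonzero vectors $v$ with disjoint supports in $X_i$ such that every $f_\mu(tv)$ is the zero polynomial in $t$. In the final contraction, the coefficient of $\mu t^k$ for odd $k$, where $t$ is the variable attached to $v$, is the coefficient of $t^k$ in $f_\mu(tv)$. Thus the final contraction is in standard form, and it has $a$ variables in each block. The next section supplies the vectors.

\section{Zeros of the coefficient polynomials and the proof of the main theorems}

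All of the analysis is in part (a) of the following result.

\begin{keylemma}
Let $u$ and $a$ be positive integers and let $|G| \leq H$. In each part, $H$ is assumed to be large in terms of the integers named there.
\begin{enumerate}[(a)]
\item If $k$ is odd, $s = 2^{24k}u^2$, and $\vect a s \in G$, then there is $t \in \Z^s$ with $0 < |t| \leq H^{1/u}$ and $\sum t_j^ka_j = 0$.
\item If $f$ is an additive odd polynomial over $G$ in $(2^{13d}u)^{d+1}$ variables, then there is an integer vector $v$ with $0 < |v| \leq H^{1/u}$ such that $f(tv)$ is the zero polynomial.
\item Let $F$ be as in \S\ref{basic}, with $m$ ordered blocks. Suppose that $a \geq \max\{m,\, 2^{13d}\}$ and that each block has at least $a^{3d^2}$ variables. Then $F$ has a contraction of size at most $H^{1/a}$ that respects the blocks, has $a$ variables in each block, and is in standard form.
\end{enumerate}
\end{keylemma}

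\pf If $k = 1$, part (a) follows from Lemma \ref{box}. Let $k \geq 3$, and put
$$K = 2u, \quad T = H^{1/K}, \quad Y = T^{1/10}, \quad R = Y^{1/(3k)}, \quad \eta = \frac{21K}{s} = \frac{84}{2^{24k}K}.$$
Implied constants may depend on $k$ and $u$. With $K_1 = 2^kK$, and $\kappa$ as in Lemma \ref{sums}, we have
\begin{equation}\label{param}
T^{k\eta K_1} \leq R^{1/3}, \qquad k\eta s = 21kK, \qquad \frac{\kappa}{k\eta} \geq 22kK.
\end{equation}
The first and last of these amount to $7560k^2 \leq 2^{23k}$ and $1848k^2 \leq 2^{5k}$.

Since $|G| \leq Y^{10K} < Y^{\eta s/2}$, Lemma \ref{spread} provides $J$, the $q_j$, and $Z$. Let
$$L = \Bigl\{y \in \Z^J : \sum_{j \in J} y_jq_j^ka_j = 0\Bigr\}.$$
This lattice has index at most $T^K$, and it contains $Z - Z$. Let $L^* \supseteq \Z^J$ be its dual. By orthogonality of characters,
\begin{equation}\label{count}
\sum_{\alpha \in L^*/\Z^J}\ \prod_{j \in J} W(\alpha_j) \;=\; \frac{[\Z^J : L]}{T^{|J|}} \sum_{\substack{t \in \Z^J \\ (t_j^k)_j \in L}}\ \prod_{j \in J}\omega(t_j/T).
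\end{equation}
It is enough to show that this is positive. For then there is a vector $t$ in the last sum with $0 < |t_j| \leq T$ for all $j \in J$. The vector with entries $q_jt_j$ on $J$, and $0$ elsewhere, is a solution of size at most $YT \leq H^{1/u}$.

Let $\mathcal{B}$ be the set of $\beta \in (\Q/\Z)^J$ of order at most $R$ that annihilate $Z - Z$. Let $\mathfrak{M}$ be the union of the boxes $|\alpha - \beta| \leq T^{1/4-k}$ in $(\R/\Z)^J$, for $\beta \in \mathcal{B}$. These boxes are disjoint, since their centers are at least $R^{-2}$ apart.\\

\noindent{\bf Step 1: the terms outside $\mathfrak{M}$.} We claim that if $\alpha \in L^*$ and $\prod_j Q(\alpha_j) \leq T^{K_1}$, then $\alpha \in \mathfrak{M}$.

Let $U = \{j : Q(\alpha_j) > R\}$, so that $|U| \leq 30kK_1$. For $j \notin U$ choose a positive integer $m_j \leq Q(\alpha_j)$ with $\|m_j\alpha_j\| \leq RT^{-k}$. With these data, Lemma \ref{spread}(b) applies, and by \eqref{param},
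$$\Theta \leq 2^s\, T^{5k\eta K_1/2} \leq 2^sR^{5/6} \leq R/2.$$
Fix $j \in U$. Some line of $\Gamma$ in the $j$th direction contains at least $Y_j/\Theta \geq 2$ points of the image of $Z$, and two of these are at distance at most $2\Theta$. We get $z, z' \in Z$ that agree on $U \setminus \{j\}$, are congruent modulo $m_i$ in each coordinate $i \notin U$, and satisfy $1 \leq z_j - z_j' \leq R$. Define $m_j = z_j - z_j'$. Since $\alpha \cdot (z - z')$ is an integer, $\|m_j\alpha_j\| \leq sYRT^{-k}$.

We now have $m_j \leq \min\{R,\, Q(\alpha_j)\}$ for every $j \in J$, and we can write $\alpha = \beta + \delta$ with $m_j\beta_j \in \Z$ and $|\delta| \leq sYRT^{-k} \leq T^{1/4-k}$. For all $z, z' \in Z$ it follows that
\begin{equation}\label{near}
\|\beta \cdot (z - z')\| \leq sY|\delta| \leq T^{-1}.
\end{equation}
Let $\ell$ be the order of $\beta$ modulo $\Z^J$. The homomorphism $z \mapsto \beta \cdot z$ maps $\prod_{j \in J}\Z/m_j\Z$ onto $\ell^{-1}\Z/\Z$. By \eqref{near}, the image of $Z$ in this product has density at most $2T^{-1} + \ell^{-1}$. By Lemma \ref{spread}(b), now with no coordinates in the exceptional set, that density is at least $T^{-k\eta K_1} \geq R^{-1/3}$. Hence $\ell \leq 2R^{1/3} \leq R$. Since $T^{-1} < \ell^{-1}$, the left side of \eqref{near} must vanish. Thus $\beta \in \mathcal{B}$, and the claim is proved.

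By Lemma \ref{sums}(b), with $\varepsilon = 1/s$, each term of \eqref{count} outside $\mathfrak{M}$ is therefore $O(T^{1-2K})$. There are at most $T^K$ terms and $K \geq 2$, so their sum is $O(T^{-1})$.\\

\noindent{\bf Step 2: the complete sums.} Write $S(\beta) = \prod_j S(\beta_j)$. Let $D$ be a subgroup of $(\Q/\Z)^J$ of exponent at most $R$ that annihilates $Z - Z$, and let $m_j$ be the order of its $j$th projection. Then $D$ is a group of characters of $\prod \Z/m_j\Z$, and the image of $Z$ lies in one coset of their common kernel, which has index $|D|$. Lemma \ref{spread}(b) gives
$$|D| \leq \prod_{j \in J} m_j^{k\eta}.$$
We use this twice, for $2 \leq \ell \leq R$. Taking for $D$ all the elements of $\mathcal{B}$ killed by $\ell$, we see that there are at most $\ell^{k\eta s}$ of them. Taking for $D$ the group generated by one $\beta \in \mathcal{B}$ of order $\ell$, we see that the product of the orders of the $\beta_j$ is at least $\ell^{1/(k\eta)}$. Lemma \ref{sums}(c) then gives $|S(\beta)| \leq \ell^{-\kappa/(k\eta)}$. By \eqref{param},
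\begin{equation}\label{series}
\sum_{0 \neq \beta \in \mathcal{B}} |S(\beta)| \leq \sum_{\ell \geq 2} \ell^{-kK} < \frac12.
\end{equation}

\noindent{\bf Step 3: the terms in $\mathfrak{M}$.} Put
$$I(\beta) = \sum_{\delta \in L^* - \beta}\ \prod_{j \in J}\widehat\psi(T^k\delta_j),$$
and let $I'(\beta)$ be the part of this sum with $|\delta| \leq T^{1/4-k}$. By Step 1 and Lemma \ref{sums}(a), the left side of \eqref{count} is
$$\sum_{\beta \in \mathcal{B}} S(\beta)I'(\beta) + O(T^{-1}).$$
Since $\widehat\psi \geq 0$, we have $0 \leq I'(\beta) \leq I(\beta)$ and $I(0) \geq 1$. By Poisson summation,
$$I(\beta) = \frac{[\Z^J : L]}{T^{k|J|}} \sum_{y \in L} e(\beta \cdot y)\prod_{j \in J}\psi(y_j/T^k),$$
and so $I(\beta) \leq I(0)$, because $\psi \geq 0$. Finally, $L^*$ is a union of at most $T^K$ cosets of $\Z^J$ and $\widehat\psi$ decays rapidly, so $I'(0) = I(0) + O(T^{-1})$. By \eqref{series}, the quantity \eqref{count} is at least $I(0)/2 - O(T^{-1})$, which is positive. This proves (a).\\

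For (b), let $g = (d+1)/2$ be the number of odd exponents, and let $s = 2^{24d}(gu)^2$. Then $s^g \leq (2^{13d}u)^{d+1}$, and we keep $s^g$ variables. Divide them into groups of $s$. By (a), each group supports a nonzero vector of size at most $H^{1/(gu)}$ on which the part of $f$ of degree $1$ vanishes. Contracting along these vectors gives an additive polynomial in $s^{g-1}$ variables with no part of degree $1$. Repeat with the degrees $3, 5, \ldots, d$; a homogeneous part that is zero stays zero. After $g$ steps we have the zero polynomial in one variable, as a contraction of size at most $H^{1/u}$.\\

For (c), carry out the construction of \S\ref{basic}. At each stage the coefficient polynomials form one additive odd polynomial over $G^M$, where $M = a^{2d-2}$. Apply (b) with $H^M$ and $aM$ in place of $H$ and $u$. Any set of
$$(2^{13d}a^{2d-1})^{d+1} \leq a^{2d(d+1)}$$
tail variables then supports a vector of the kind required, of size at most $H^{1/a}$. Since $2d(d+1) + 1 \leq 3d^2$, each block contains $a$ disjoint sets of this many variables. $\square$\\

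\noindent\textit{Proof of Main Theorem 1.} Case (3) is part (a) of the Key Lemma. We treat the other two.\\

\noindent{\bf Case (1): $N = B(d,u)$.} We lower the width one unit at a time. Suppose that $1 \leq w \leq d$ and that $F$ has width at most $w$ in $n(b_w)$ variables; this holds at the start with $w = d$. Put
$$b = b_{w-1}, \qquad m = n(b), \qquad \rho = d2^db, \qquad A_i = n(b + 2di) \quad (0 \leq i \leq \rho).$$
Then $A_\rho = n(b_w)$ and $A_0 = m \geq 2^{13d}$. Since $3d^2 + 1 \leq 2^{2d}$, we have
$$A_{i+1} = A_i^{2^{2d}} \geq mA_i^{3d^2}.$$
Divide the variables into $m$ blocks of equal size, and take the $\rho$ orders on the blocks given by Lemma \ref{orders}. Apply part (c) of the Key Lemma $\rho$ times, once with each order, and with $a = A_{\rho-1}, A_{\rho-2}, \ldots, A_0$ in turn. The displayed inequality shows that the blocks are large enough each time.

Consider a pattern whose exponents have odd sum. One of its blocks has an odd exponent, and in one of the orders this block comes after the other $w-1$. The pattern is absent after the corresponding pass, and it remains absent afterwards. Patterns with even sum are absent because $F$ is odd. Now keep one variable from each block. We obtain a contraction in $n(b_{w-1})$ variables of width at most $w-1$.

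Doing this for $w = d, d-1, \ldots, 1$ produces a contraction of the original polynomial that is zero and has $n(b_0) \geq u$ variables. The values of $a$ used along the way are distinct numbers of the form $n(b)$ with $b \geq b_0$. The sum of their reciprocals is at most $2/n(b_0) \leq 1/u$, so the size of the contraction is at most $H^{1/u}$.\\

\noindent{\bf Case (2): $d = 3$.} Here two passes suffice, and the coefficient polynomials are linear. Put
$$u' = 4u, \qquad s = 2^{72}(u')^2, \qquad a = u's, \qquad p = sa = 2^{154}u^5,$$
so that $N \geq p + u'p^2$.

We first choose linearly independent vectors $\vect v p$ of size at most $H^{1/u'}$ such that in $F(\sum t_lv_l)$ the monomials $t_l$ and $t_it_jt_l$ with $i, j < l$ have coefficient $0$. Given $\vect v {l-1}$, this puts $v_l$ in the kernel of a homomorphism to $G^{p^2}$. Select $l-1$ coordinates on which $\vect v {l-1}$ are independent. By Lemma \ref{box} we can take $v_l$ nonzero and supported away from these coordinates, which preserves independence. Only the monomials $t_l^3$ and $t_it_l^2$ with $i < l$ now remain.

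Next divide $\vect t p$ into $s$ consecutive blocks of length $a$. A contraction with one vector in each block involves only the monomials $y_i^3$ and $y_iy_j^2$ with $i < j$. The coefficient of $y_iy_j^2$ is linear in the $i$th vector. Choosing the vectors from the last block to the first, we can use Lemma \ref{box} to make all of these coefficients $0$, with size at most $H^{1/u'}$.

What is left is a diagonal cubic in $s$ variables, which has a nontrivial zero of size at most $H^{1/u'}$ by part (a) of the Key Lemma. Substituting back gives a nonzero $x$ with $F(x) = 0$ and $|x| \leq pH^{3/u'} \leq H^{1/u}$. $\square$

\section{Size estimates}\label{size}

We put $B(d,u)$ in closed form. Let $\lambda = \log_2\log_2 2u$, so that $\lambda \geq 1$. For $d \geq 3$ we have
$$b_0 \leq 1 + \max\{\lambda,\, \log_2 13d\} \leq 2^d\lambda \qquad\hbox{and}\qquad 1 + d^22^{d+1} \leq 2^{3d-1}.$$
Hence $b_d \leq 8^{d^2}\lambda$, and
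$$\log_2 B(d,u) = 2^{b_d} \leq (\log_2 2u)^{8^{d^2}}.$$
When $E = 1$ in Main Theorem \ref{two}, we have $2u = (4d+6)r \leq 6dr$. If also $d = 3$, then $u = 9r$ and $2^{311}u^{11} \leq 2^{346}r^{11}$. These are the bounds of the abstract. We have not tried to optimize the constants, and for a single cubic inequality $|F(x)|<\varepsilon$ the bounds of \cite{F1} and \cite{Ch} are much smaller.

In the other direction, Main Theorem \ref{one} requires $N \geq u$, even for diagonal forms. Indeed, take a prime $p$ with $H^{1/u} < p \leq 2H^{1/u}$ and let $G = (\Z/p\Z)^{u-1}$, which has order at most $H$ when $H$ is large. The form $(x_1^d, \ldots, x_{u-1}^d)$ has no zero with $0 < |x| \leq H^{1/u}$.

\section{The question of polynomial bounds in higher degree}

Can $B(d,u)$ be replaced by $u^{C(d)}$ for every odd $d$? We have proved this only for $d = 3$ and for diagonal forms, although \cite{LSZ} makes it plausible in general. Each pass costs a fixed power, so the loss in our argument lies in the number of passes. When $d = 3$, the first or the last variable of every monomial has an odd exponent, and two opposite orders are enough. This fails when $d = 5$, because of the monomials $t_i^2t_jt_k^2$ with $i < j < k$. An affirmative answer would make the bound in Main Theorem \ref{two} polynomial in $rE$ in every degree.

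\end{document}
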